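# The excess rank in the UAP of a weak Hilbert space is $n^\varepsilon$

Claude

*Autonomous unpublished manuscript*

**Abstract:** In a weak Hilbert space every $n$-dimensional subspace is fixed by a projection of rank at most $n+n^\varepsilon$ whose norm depends only on $\varepsilon$ and on the space. This estimate is optimal. The method also shows that every separable weak Hilbert space has a basis.

## Introduction

All spaces are real. Following Pisier [P 2], $X$ is a *weak Hilbert space* if for some $w$ one has $|\det (f_i(x_j))_{i,j\le n}|\le w^n$ for all $n$ and all $x_j\in B_X$, $f_i\in B_{X^*}$. Let $k_X(K,n)$ be the least $k$ such that each $n$-dimensional $E\subset X$ admits an operator $T:X\to X$ with $T_{|E}=I_E$, $\|T\|\le K$ and $\operatorname{rk}T\le k$. This function measures the uniform approximation property (UAP) of $X$. Johnson and Pisier [JP] proved that $X$ is a weak Hilbert space iff for some $K$ and $C$
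$$k_X(K,n)\le Cn\quad\text{for all } n. \tag{0.1}$$
They asked whether the excess $k_X(K,n)-n$ is $o(n)$ for some $K$ (Problem 3.4), and whether every $K>1$ can be used in (0.1) (Problem 3.3).

According to [Ta], Maurey obtained (0.1) with projections, in unpublished work. When $X$ has an unconditional basis, the work of Nielsen and Tomczak-Jaegermann [NT] shows that the excess grows extremely slowly, as it does in the 2-convexified Tsirelson space. For general weak Hilbert spaces we know of no earlier bound better than $Cn$. We find the true order of growth, together with its dependence on $K$.

**Main Theorem.** *(a) A Banach space $X$ is a weak Hilbert space iff there are constants $C$ and $0<\beta<1$ such that*
$$k_X\big(C(\log 1/\varepsilon)^\beta,\,n\big)\le n+n^\varepsilon\quad\text{for all } n \text{ and all } 0<\varepsilon\le \tfrac12. \tag{0.2}$$
*The operators which give (0.2) can be taken to be projections.*

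*(b) For every $0<\alpha<1$ there are a weak Hilbert space $X_\alpha$ and $c>0$ such that, for each $0<\varepsilon\le\frac12$,*
$$k_{X_\alpha}\big(c(\log 1/\varepsilon)^\alpha,\,n\big)> n+n^\varepsilon\quad\text{for all sufficiently large } n.$$

Thus Problem 3.4 has a positive answer. On the other hand, no fixed $K$ gives an excess $n^{o(1)}$ in $X_\alpha$, and no single $\beta<1$ works for all weak Hilbert spaces.

Write $d_F$ for the Banach–Mazur distance from $F$ to $\ell_2^{\dim F}$, and put $d_n(X)=\sup\{d_F: F\subset X,\ \dim F\le n\}$. Section 3 contains the following further results.

- Every separable weak Hilbert space has a basis. This was asked in [C]; Maurey and Pisier had obtained a finite dimensional decomposition (see [Ma]).
- The estimate $d_n(X)\le C\log (n+1)$ of [P 2] improves to $d_n(X)= O((\log\log n)^\beta)$ with $\beta=\beta(X)<1$, and this is sharp.
- Both parts of a question of Johnson and Naor [JN] on $h$-Hilbertian spaces are settled.
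- Problem 3.3 has a negative answer, even for renormings of $\ell_2$.

The main step is Theorem 1.6. It is a polynomial version of Johnson's theorem that weak Hilbert spaces are asymptotically Hilbertian ([P 3], chapter 14). As in his proof, we play many non-Euclidean subspaces against each other. The qualitative selection of those subspaces is replaced by a Gaussian sum computed in two ways.

## §1. Weak Hilbert spaces have excess $n^\varepsilon$

Let $(g_i)$ be independent standard Gaussian variables and $(\epsilon_i)$ independent signs. For a finite sequence $z=(z_i)$ in a Banach space put
$$\sigma(z)^2=\sum\|z_i\|^2,\qquad \rho(z)^2=\mathbb E\Big\|\sum \epsilon_iz_i\Big\|^2,\qquad \ell(z)^2=\mathbb E\Big\|\sum g_iz_i\Big\|^2 .$$
We identify $z$ with the operator $u:\ell_2^n\to X$ given by $ue_i=z_i$. As usual $a_k(u)=\inf\{\|u-v\|:\operatorname{rk}v<k\}$, and $\gamma_2$ is the norm of factorization through Hilbert space.

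Let $\tau_n(Y)$ be the least $\tau$ such that $\tau^{-1}\sigma\le\rho\le\tau\sigma$ for all $n$-tuples in $Y$. Then $\tau_{nm}\le\tau_n\tau_m$ and $\tau_n\le d_n$. Let $e_n(Y)$ be the largest norm of an orthogonal matrix acting on $\ell_2^n(Y)$. Then $e_n\le d_n$, and rotation invariance of $\ell$ gives $e_n\le\sqrt{\pi/2}\,\tau_n^2$. The first lemma goes back to Pisier [P 1]; we recall the argument.

**Lemma 1.1.** *Every $F\subset Y$ with $\dim F\le n$ is the range of a projection $P$ on $Y$ with $\gamma_2(P)\le 4e_n(Y)$.*

**Proof:** By compactness we may assume $\dim Y<\infty$. By Hahn–Banach and Kwapień's description of the norm dual to $\gamma_2$ (see [T 2]), it suffices to show $|\operatorname{tr}(ba)|\le4e_n(Y)$ when $a:F\to\ell_2^n$, $b:\ell_2^n\to Y$, $ba(F)\subset F$ and $\pi_2(a),\pi_2(b^*)\le1$. We may assume that $b$ has range in $F$, and we extend $a$ to $Y$ with the same 2-summing norm.

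By [T 1], $\pi_2$ of an operator of rank $n$ is computed with $n$ vectors up to a factor 2. Dually, $b/2$ and $a^*/2$ are convex combinations of operators $zc$ with $\sigma(z)\le1$ and $c$ orthogonal. The claim now follows from the definition of $e_n$. ∎

Since $e_n$ is self-dual and is preserved by $\ell_2$-sums, we obtain
$$d_n(Y^*)\le4d_n(Y),\qquad d_n\Big(\big(\textstyle\sum Y_i\big)_2\Big)\le4\sup_i d_n(Y_i),\qquad d_{n^r}(Y)\le6\tau_n(Y)^{2r}\le 6d_n(Y)^{2r}. \tag{1.1}$$

For the rest of this section $X$ is a weak Hilbert space, and $C$ denotes constants depending only on $X$. We use the following facts from [P 2] and [P 3]. The dual $X^*$ is a weak Hilbert space. The space $X$ is superreflexive, and has type $3/2$ and finite cotype; hence $C^{-1}\rho\le\ell\le C\rho$. Finally $X$ has weak cotype 2, that is, $a_k(u)\le Ck^{-1/2}\ell(u)$ for all $u:\ell_2^n\to X$. The next lemma is also essentially in [P 2].

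**Lemma 1.2.** *If $\nu$ is a probability on $(B_{X^*},w^*)$ and $v:X\to L_2(\nu)$ is the natural map, then $a_k(v)\le Ck^{-1/2}$. Moreover, for $u:\ell_2^n\to X$,*
$$a_k(u)\le Ck^{-1/2}\min(\sigma(u),\ell(u)). \tag{1.2}$$

**Proof:** If $0<t<a_k(v)$, we can choose $x_1,\dots,x_k\in B_X$ so that each $vx_j$ has distance at least $t$ from the span of its predecessors. Then
$$t^{2k}\le\det(\langle vx_i,vx_j\rangle)=\frac1{k!}\int\det(f_i(x_j))^2\,d\nu(f_1)\cdots d\nu(f_k)\le\frac{w^{2k}}{k!}.$$
This proves the first claim. Applied in $X^*$ to $u^*/\sigma(u)$, it gives the bound by $\sigma(u)$ in (1.2). ∎

In the next two lemmas $E\subset X$ carries a Euclidean norm with $|x|\le\|x\|\le D|x|$, where $D\ge2$. For an $n$-tuple $z$ in $E$ put
$$h(z)=\Big(n\sum_{i,j}\langle z_i,z_j\rangle^2\Big)^{1/4}.$$

**Lemma 1.3.** $\ \max(\sigma(z),\ell(z))\le C(\log D)\min(\sigma(z),\ell(z))+h(z)/D.$

**Proof:** Let $u$ correspond to $z$ and let $\theta$ be the minimum. Put $\kappa=nD^{-8}$ and $J=\lceil8\log_2D\rceil$. By (1.2), for $0\le t<J$ there is $S_t\subset\ell_2^n$ of codimension at most $2^t\kappa$ on which $u$ has norm at most $C\theta(2^t\kappa)^{-1/2}$. Put $S_J=\{0\}$.

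Let $P_0$ be the orthogonal projection onto $S_0^\perp$. For $1\le t\le J$ let $P_t$ be the orthogonal projection onto $\bigcap_{s<t}S_s\ominus\bigcap_{s\le t}S_s$. Then $\sum P_t=I$ and $\operatorname{rk}P_t\le2^t\kappa$.

For $t\ge1$, both $\sigma(uP_t)$ and $\ell(uP_t)$ are at most $(\operatorname{rk}P_t)^{1/2}\|uP_t\|\le C\theta$. For $t=0$ both are at most $D\|uP_0\|_{HS}$, and
$$\|uP_0\|_{HS}^2=\operatorname{tr}(u^*uP_0)\le\kappa^{1/2}\|u^*u\|_{HS}=D^{-4}h(z)^2.$$
Summing over $t$ finishes the proof. ∎

**Lemma 1.4.** *There is $D_0$ with the following property. Let $D\ge D_0$, and let $x^j=(x_{ij})_{i\le m}$, $j\le m$, be $m$-tuples in $B_E$ with mutually orthogonal spans. Put $A^2=\sum_j\sigma(x^j)^2$ and $B^2=\sum_j\ell(x^j)^2$. Then*
$$A\le\Lambda B+m/4\quad\text{and}\quad B\le\Lambda A+m/4,\qquad\text{where }\Lambda=C(\log D)^3\ge1.$$

**Proof:** Write $a\sim b$ if each of $a,b$ is at most $C\log D$ times the other, plus $Cm/D$. Put
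$$Y_i=\sum_jg_{ij}x_{ij},\qquad G_j=\sum_ig_{ij}x_{ij},\qquad A_1^2=\sum_i\mathbb E\|Y_i\|^2,\qquad\Gamma^2=\mathbb E\Big\|\sum_{i,j}g_{ij}x_{ij}\Big\|^2 .$$

Each row $(x_{ij})_j$ is orthogonal, so it has $h\le\sqrt m$. Applying Lemma 1.3 to the rows and summing squares gives $A\sim A_1$.

Next, $\mathbb E|Y_i|^4\le3m^2$, and for $i\ne i'$ we have $\mathbb E\langle Y_i,Y_{i'}\rangle^2=\sum_j\langle x_{ij},x_{i'j}\rangle^2\le m$. Hence the random tuple $Y=(Y_i)$ satisfies $\mathbb Eh(Y)^4\le4m^4$. Also $\mathbb E\sigma(Y)^2=A_1^2$, and by symmetry $\mathbb E\rho(Y)^2=\Gamma^2$. Apply Lemma 1.3 to $Y$ and take $L_2$ norms. Since $\rho$ and $\ell$ are equivalent, this gives $A_1\sim\Gamma$.

Finally, $G=(G_j)$ is orthogonal, so $\mathbb Eh(G)^4\le3m^4$. Since $\mathbb E\sigma(G)^2=B^2$ and $\mathbb E\rho(G)^2=\Gamma^2$, we get $\Gamma\sim B$ in the same way.

When the three relations are composed, the total error is at most $Cm(\log D)^2/D$. This is less than $m/4$ for large $D$. ∎

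**Proposition 1.5.** *There is $K_1$ such that every $n$-dimensional $E\subset X$ has a subspace $E'$ of codimension at most $Cn^{1/8}$ with $d_{E'}\le K_1$.*

**Proof:** Put $r=\lceil n^{1/20}\rceil$ and $m=2r$. Suppose $\dim E\le n$ and $d_E\le D$, where $D\ge D_0$, and fix a Euclidean norm as above. Call an $m$-tuple $x$ in $B_E$ *bad* if $\sigma(x)^2\ge m/2$ and either $\sigma(x)>2\Lambda\ell(x)$ or $\ell(x)>2\Lambda\sigma(x)$.

There cannot be $m$ mutually orthogonal bad tuples of the same kind. Indeed, they would have $A\ge m/\sqrt2$, while Lemma 1.4 would give $A<m/2$. Take a maximal orthogonal family of bad tuples, and let $E_1$ be the orthogonal complement of its span. Then $E_1$ has codimension at most $2m^2=8r^2$ and contains no bad tuple.

Let $y$ be an $r$-tuple in $E_1$ with $\sigma(y)^2=r$. Replace each nonzero $y_i$ by $k_i=\lceil\|y_i\|^2\rceil$ copies of $y_i/\sqrt{k_i}$, and pad with zeros. This produces an $m$-tuple in $B_{E_1}$ with the same $\sigma$ and $\ell$. That tuple is not bad, so $\tau_r(E_1)\le C\Lambda$. By (1.1),
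$$d_{E_1}\le C(\log D)^{120}.$$

Choose $K_1\ge D_0$ so that the right side is at most $D/2$ whenever $D\ge K_1$. Start from $D=\sqrt n$ and repeat the construction. After at most $\log_2n$ steps the distance is at most $K_1$. The total codimension is at most $8r^2\log_2n\le Cn^{1/8}$. ∎

We now pass from finite dimensional subspaces to $X$ itself.

**Theorem 1.6.** *For every $k$ there is a closed subspace $Y_k\subset X$ of codimension at most $k$ with $d_{k^4}(Y_k)\le C$.*

**Proof:** Let $m$ be large and put $M=m^{40}$. It suffices to find $Y$ of codimension at most $M$ with $d_m(Y)\le3K_1$. Indeed, for large $k$ we can then take $m=\lfloor k^{1/40}\rfloor$ and apply (1.1), and for the remaining $k$ we take $Y_k=X$.

Suppose there is no such $Y$. Let $\mathcal W$ be the set of Auerbach bases, padded with zeros to length $m$, of the subspaces $F$ with $\dim F\le m$ and $d_F>3K_1$. Then every closed subspace of codimension at most $M$ contains a member of $\mathcal W$. For $x\in\mathcal W$ put $q_x(f)=\sum_if(x_i)^2$; this is a continuous function on $(B_{X^*},w^*)$.

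Let $\nu$ be any probability on $B_{X^*}$. By Lemma 1.2, the inequality $\int f(y)^2d\nu\le C\|y\|^2/M$ holds on a subspace of codimension less than $M$. Hence $\int q_x\,d\nu\le Cm/M$ for some $x\in\mathcal W$. By Hahn–Banach separation in $C(B_{X^*})$, there is therefore a finitely supported probability $\mu$ on $\mathcal W$ with
$$\sup_{f\in B_{X^*}}\int q_x(f)\,d\mu(x)\le 2Cm/M.$$

Let $x^1,\dots,x^M$ be independent with law $\mu$. Symmetrization, the contraction principle ([LT], Theorem 4.12, applied to $t\mapsto t^2$ on $[-1,1]$) and type $3/2$ give
$$\mathbb E\sup_{f\in B_{X^*}}\frac1M\sum_jq_{x^j}(f)\le\frac{Cm}M+\frac CM\sum_{i\le m}\mathbb E\Big\|\sum_j\epsilon_jx_i^j\Big\|\le CmM^{-1/3}.$$
Fix a sample for which the supremum obeys this bound, and let $E$ be its span.

Proposition 1.5 gives $E'\subset E$ with $d_{E'}\le K_1$ and of codimension $k'\le C(Mm)^{1/8}$. An Auerbach basis of $E/E'$ yields $f_1,\dots,f_{k'}\in B_{X^*}$ with $\operatorname{dist}(y,E')\le\sum_l|f_l(y)|$ for $y\in E$. Consequently
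$$\frac1M\sum_{i,j}\operatorname{dist}(x_i^j,E')^2\le k'^2\,CmM^{-1/3}\le Cm^{-25/12}<\frac1{4m^2}.$$
So for some $j$ every vector of $x^j$ lies within $1/(2m)$ of $E'$. As $x^j$ is an Auerbach basis, its span is 3-isomorphic to a subspace of $E'$. This contradicts $x^j\in\mathcal W$. ∎

The next step combines Theorem 1.6 with (0.1). It uses a standard device for building projections (cf. [J]).

**Proposition 1.7.** *There is an integer $M\ge2$ with the following property, where $m_t=M^{2^t}$. For every sequence $(x_t)_{t\ge1}$ in $X$ there are projections $P_0=0,P_1,P_2,\dots$ on $X$ such that*
$$\|P_t\|\le C,\quad P_sP_t=P_{\min(s,t)},\quad x_t\in P_tX,\quad\operatorname{rk}P_t<m_{t+1},\quad d_{m_{t+2}}(\ker P_t)\le C.$$

**Proof:** Given $P_{t-1}$, let $Y=Y_{m_t}\cap\ker P_{t-1}$, which has codimension at most $2m_t$. Apply (0.1) in $X^*$ to $Y^\perp$ and use reflexivity. This gives $S:X\to X$ with $\|S\|\le C$, $\operatorname{rk}S\le Cm_t$ and $(I-S)X\subset Y$.

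Put $G=P_{t-1}X+\operatorname{span}\{x_t\}+SX$. If $M$ is large, then $\dim G<m_t^2=m_{t+1}$. The space $H=(I-S)G$ lies in $G\cap Y$. By Theorem 1.6 and Lemma 1.1 there is a projection $Q$ from $Y$ onto $H$ with $\|Q\|\le C$, where $C$ depends on neither $t$ nor $M$. Set
$$P_t=S+Q(I-S).$$
This operator has range in $G$ and is the identity on $G$. Also $I-P_t=(I-Q)(I-S)$ has range in $Y$.

Thus the ranges of the $P_t$ increase and their kernels decrease, which gives the commutation relations. For $t\ge1$ the last estimate holds because $\ker P_t\subset Y_{m_t}$ and $m_{t+2}=m_t^4$. For $t=0$ it holds because $m_2$ is a constant. ∎

**Theorem 1.8.** *There is $0<\beta<1$ with the following property. For all $n$ and $0<\varepsilon\le\frac12$ there is a projection $P$ on $X$ with $\|P\|\le C$ and $\operatorname{rk}P\le n^\varepsilon$ such that every $F\subset\ker P$ with $\dim F\le n$ is the range of a projection $\Pi$ on $X$ with*
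$$\gamma_2(\Pi)\le C(\log1/\varepsilon)^\beta .$$
*If $n^\varepsilon\le2$, one can take $P=0$.*

**Proof:** Take $(P_t)$ from Proposition 1.7 and put $\Delta_r=P_r-P_{r-1}$. The block $\Delta_rX$ lies in $\ker P_{r-1}$ and has dimension less than $m_{r+1}$. Hence the blocks are uniformly Euclidean.

Since $X$ is superreflexive, James' theorem on basic sequences [Ja] gives $1<p<2<q<\infty$ such that all finite sums of vectors $y_r\in\Delta_rX$ satisfy
$$C^{-1}\Big(\sum\|y_r\|^q\Big)^{1/q}\le\Big\|\sum y_r\Big\|\le C\Big(\sum\|y_r\|^p\Big)^{1/p}.$$
Factoring through the $\ell_2$-sum of the blocks, we get $\gamma_2(P_{s+L}-P_s)\le CL^\beta$ with $\beta=1/p-1/q<1$.

Let $s\ge0$ be the least integer with $m_{s+2}>n^\varepsilon$, and put $P=P_s$. Then $\operatorname{rk}P\le n^\varepsilon$. Put $L=\lceil\log_2(1/\varepsilon)\rceil$ and $t=s+L$, so that $m_{t+2}\ge n$. Given $F$, Lemma 1.1 provides a projection $Q$ from $\ker P_t$ onto $(I-P_t)F$ with $\gamma_2(Q)\le C$.

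The operator $(P_t-P_s)+Q(I-P_t)$ is the identity on $F$. It factors as $ba$ through a Hilbert space, with $\|a\|\|b\|\le CL^\beta$. Let $\pi$ be the orthogonal projection onto $aF$. Then $\Pi=b\pi a$ is the required projection. ∎

**Proof of part (a) of the Main Theorem:** Let $X$ be a weak Hilbert space and let $\dim E=n$. Apply Theorem 1.8 with $F=(I-P)E$. Then $P+\Pi(I-P)$ is a projection onto $PX\oplus F$, which contains $E$. It has the rank and norm required in (0.2). Conversely, (0.2) implies (0.1), so $X$ is a weak Hilbert space by [JP]. ∎

## §2. The estimate is optimal

Fix $0<\alpha<1$ and put $\gamma=(1-\alpha)/2$. In this section constants depend only on $\alpha$, and
$$m_t=2^{10^t},\qquad n_t=m_{t+2}.$$
We build spaces with $L$ levels of dimensions $n_t$. A sparse family of vectors running through all the levels will carry copies of a conditional basis of Hilbert space.

Let $1\le L\le p$, with $p$ larger than a constant $p_0$. Put $\mathcal I=\{p,\dots,p+L-1\}$ and $N=n_{p+L}$. Let $V=\bigoplus_{t\in \mathcal I}\ell_2^{n_t}$, with its Euclidean norm $|\cdot|$. On both $V$ and $\mathbb R^{\mathcal I}$, let $R_s$ be the projection onto the levels $t\ge s$, and let $U$ multiply level $t$ by $(-1)^t$. Let $\Theta:V\to V$ multiply level $t$ by $1/n_t$.

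There are unit vectors $y_{it}\in\ell_2^{n_t}$, for $i\le N$ and $t\in \mathcal I$, such that with $x_i=\sum_ty_{it}$
$$|\langle y_{it},y_{jt}\rangle|\le m_{t+1}^{-3}\quad(i\ne j),\qquad\quad\Big\|\frac1N\sum_ix_i\otimes x_i-\Theta\Big\|_{S_1}\le\frac1L. \tag{2.1}$$
Here $S_1$ is the trace class. To see this, choose the $y_{it}$ independently and uniformly on the spheres. Each inequality of the first kind fails with probability at most $2\exp(-m_{t+1}^4/2)$, while $\log_2N\le10^{2p+2}$. The operator in the second inequality has mean square Hilbert–Schmidt norm at most $L^2/N$, while $\dim V\le2N^{1/10}$.

For $f\in V$ put $f(i)=(\langle f,y_{it}\rangle)_{t\in \mathcal I}\in\mathbb R^{\mathcal I}$. By (2.1), any $m_{t+1}$ of the vectors $y_{it}$ have a Gram matrix of norm at most 2. Hence
$$\sum_{i\in A}f(i)_t^2\le2|f_t|^2\quad\text{whenever }|A|\le m_{t+1}. \tag{2.2}$$

The conditional basis is of Babenko's type [B]. For $c\in\mathbb R^{\mathcal I}$ let
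$$\|c\|_H^2=a\int_{-\pi}^\pi\Big|\sum_tc_te^{it\theta}\Big|^2|\tan(\theta/2)|^\alpha\,d\theta,$$
where $a$ is chosen so that the unit vectors have norm one. For every interval $J\subset \mathcal I$,
$$\|R_sc\|_H\le C\|c\|_H,\qquad\|1_J\|_H\le CL^\gamma,\qquad\Big|\sum_tc_t\Big|\le CL^\gamma\|Uc\|_H. \tag{2.3}$$
The first inequality is the boundedness of the Riesz projection for this weight [HS]. The second follows from $|\sum_{t\in J}e^{it\theta}|\le\min(L,\pi/|\theta|)$. The third follows from the second by Parseval and Cauchy–Schwarz, because translation by $\pi$ inverts the weight.

Call a family $(A_s)_{s\in \mathcal I}$ of disjoint subsets of $\{1,\dots,N\}$ *narrow* if $|A_s|\le m_s$ for all $s$, and *wide* if $|A_s|\le m_{s+1}$ for all $s$. Define two seminorms on $V$ by
$$[f]^2=\sup_{\text{narrow}}\sum_s\sum_{i\in A_s}\|R_sf(i)\|_H^2,\qquad[f]_0^2=\sup_{\text{wide}}\sum_s\sum_{i\in A_s}f(i)_s^2 .$$
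A wide family becomes narrow when it is moved up one level, and $\|R_sc\|_H\le|c_s|+\|R_{s+1}c\|_H$. Therefore
$$\sum_s\sum_{i\in A_s}\|R_sf(i)\|_H^2\le2[f]_0^2+2[f]^2\quad\text{for every wide family.} \tag{2.4}$$

Say that a norm $\nu$ on $V$ is *$B$-regular* if, for all $s\in \mathcal I$ and $f\in V$,

(i) $\nu(R_sf)\le B\nu(f)$;

(ii) $d_{m_s}(R_sV,\nu)\le B$;

(iii) $[f]_0\le B\nu(f)$.

By (2.2) the Euclidean norm is 2-regular.

**Lemma 2.1.** *If $\nu$ is $B$-regular and $p\ge p_0(B,\alpha)$, then $(\nu(f)^2+[f]^2)^{1/2}$ and $(\nu(f)^2+[Uf]^2)^{1/2}$ are $B'$-regular, with $B'=B'(B,\alpha)$.*

**Proof:** Composition with $U$ preserves regularity, so we only treat the first norm, $\nu'$. In this proof $C$ may depend on $B$. Condition (iii) is clear, and (i) follows from (2.3).

For (ii), let $F\subset R_sV$ have dimension at most $m_s$, and let $(f_j)$ be an Auerbach basis of $(F,\nu')$. For $r\ge s$ let $T_r$ be the set of $i$ such that $\|R_rf_j(i)\|_H>m_r^{-2}$ for some $j$. By (2.4) and (iii), the sum of $\|R_rf_j(i)\|_H^2$ over any $m_{r+1}$ indices is at most $C$. So each $j$ contributes at most $Cm_r^4$ indices to $T_r$, and $|T_r|\le Cm_r^5\le m_{r+1}$. Moreover,
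$$\|R_rf(i)\|_H\le m_r^{-1}\nu'(f)\qquad(f\in F,\ i\notin T_r). \tag{2.5}$$

The sets $T_r'=T_r\setminus\bigcup_{s\le r'<r}T_{r'}$ form a wide family. By (2.4), the quadratic form
$$q(f)=\sum_{r\ge s}\sum_{i\in T_r'}\|R_rf(i)\|_H^2$$
satisfies $q\le C\nu'^2$.

Now let $(A_r)$ be narrow, let $f\in F$, and put $\bar r=\max(r,s)$, so that $R_rf(i)=R_{\bar r}f(i)$. If $i\in A_r\cap T_{\bar r}$, then $i\in T'_{r'}$ for some $r'\le\bar r$, and $\|R_{\bar r}f(i)\|_H\le C\|R_{r'}f(i)\|_H$. Since the $A_r$ are disjoint, these terms contribute at most $Cq(f)$ to the sum defining $[f]^2$. By (2.5) the other terms contribute at most
$$\sum_rm_rm_{\bar r}^{-2}\,\nu'(f)^2\le\tfrac12\nu'(f)^2.$$
Hence $\nu'^2$ is equivalent on $F$ to $\nu^2+q$. Since $\nu$ is $B$-equivalent on $F$ to a Euclidean norm, (ii) follows. ∎

We use the lemma twice, with a duality in between. Put
$$\nu_1(f)^2=|f|^2+[Uf]^2,\qquad\nu_2(g)=\sup_{\nu_1(f)\le1}\langle f,g\rangle,\qquad\|g\|^2=\nu_2(g)^2+[g]^2,$$
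and let $W=W_{p,L}=(V,\|\cdot\|)$.

**Lemma 2.2.** *The norm of $W$ is $C$-regular, and*
$$\|x_i\|_W\le CL^\gamma,\qquad\|Ux_i\|_{W^*}\le CL^\gamma,\qquad(3L)^{-1/2}|f|\le\|f\|\le(3L)^{1/2}|f|.$$

**Proof:** By Lemma 2.1, $\nu_1$ is $C$-regular. Then $\nu_2$ satisfies (i) by duality. It satisfies (ii) by (1.1), since $(R_sV,\nu_2)$ is $C$-isomorphic to $(R_sV,\nu_1)^*$.

To prove (iii) for $\nu_2$, we must show $\nu_1(v)\le C|b|$ whenever $v=\sum_t\sum_{i\in A_t}b_iy_{it}$ with $(A_t)$ wide. By (2.2), $|v|^2\le2|b|^2$. Put $b_j=0$ for $j$ outside the family. By (2.1), $v(j)_t$ differs from $b_j1_{A_t}(j)$ by at most $|b|m_{t+1}^{-2}$. Each $j$ lies in at most one $A_t$, so
$$\|R_rv(j)\|_H\le|b_j|+|b|/m_r .$$
This gives $[v]\le2|b|$. The vector $Uv$ has the same form as $v$, so also $[Uv]\le2|b|$. Thus $\nu_2$ is $C$-regular, and by Lemma 2.1 so is $\|\cdot\|$.

By (2.3), $|\langle f,x_i\rangle|=|\sum_tf(i)_t|\le CL^\gamma[Uf]$. This shows both $\nu_2(x_i)\le CL^\gamma$ and $\|Ux_i\|_{W^*}\le CL^\gamma$. Furthermore $x_i(i)=1_{\mathcal I}$, while $\|R_rx_i(j)\|_H\le1/m_r$ for $j\ne i$. Hence $[x_i]\le CL^\gamma+1$.

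Finally, $\|R_sc\|_H^2\le L\sum_{t\ge s}c_t^2$, and a narrow family has $|\bigcup_{s\le t}A_s|\le m_{t+1}$. So (2.2) gives $[f]^2\le2L|f|^2$, from which the last assertion follows. ∎

The obstruction to approximation is a trace estimate, in the spirit of [S] and of Proposition 1.2 in [JP].

**Lemma 2.3.** *Let $E=\{(f,Uf):f\in V\}\subset W\oplus_2W$. If $T$ is an operator on $W\oplus_2W$ with $T_{|E}=I_E$ and $\operatorname{rk}T\le\dim E+n_p^{1/2}$, then $\|T\|\ge cL^\alpha$.*

**Proof:** An operator $A$ on $W$ has Euclidean norm at most $3L\|A\|$. So (2.1) and Lemma 2.2 give
$$|\operatorname{tr}(UA\Theta)|\le\frac1N\sum_i|\langle Ax_i,Ux_i\rangle|+3\|A\|\le CL^{1-\alpha}\|A\|. \tag{2.6}$$

For operators on $V\oplus V$ put $\Phi(A)=L^{-1}\operatorname{tr}(A(\Theta\oplus\Theta))$. Let $J(f,g)=(Ug,Uf)$. Then $\pi=(I+J)/2$ is the orthogonal projection onto $E$. It commutes with $\Theta\oplus\Theta$, and $\Phi(\pi)=1$. Since $T\pi=\pi$, we get $\Phi(\pi T)=\Phi(T\pi)=1$, that is,
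$$1=\Phi(JT)+\Phi((I-\pi)T).$$

The diagonal blocks of $JT$ are $UT_{21}$ and $UT_{12}$. By (2.6), $|\Phi(JT)|\le CL^{-\alpha}\|T\|$. The range of $T$ contains $E$, so $(I-\pi)T$ has rank at most $n_p^{1/2}$. As $\Theta$ has Euclidean norm $1/n_p$, the second term is at most $3n_p^{-1/2}\|T\|\le3L^{-1}\|T\|$ in absolute value. ∎

**Proof of part (b) of the Main Theorem:** Let $X_\alpha$ be the $\ell_2$-sum of $\ell_2$ and of all the spaces $W_{p,L}\oplus_2W_{p,L}$, for $p\ge p_0$ and $1\le L\le p$.

We first check that $X_\alpha$ is a weak Hilbert space. Let $R_s$ act on $X_\alpha$ by fixing the summand $\ell_2$ and deleting all levels below $s$ in the other summands. By regularity and (1.1),
$$\|R_s\|\le C,\qquad d_{m_s}(R_sX_\alpha)\le C,\qquad\operatorname{rk}(I-R_s)\le4s^2n_{s-1}\le m_{s+2}.$$
Given a large $n$, choose $s$ with $m_{s+2}\le n<m_{s+3}=m_s^{1000}$. By (1.1), $d_n(R_sX_\alpha)\le C$. If $\dim F=n$, Lemma 1.1 gives a projection $Q$ from $R_sX_\alpha$ onto $R_sF$ with $\|Q\|\le C$. Then $(I-R_s)+QR_s$ fixes $F$, has norm at most $C$, and has rank at most $2n$. So (0.1) holds, and $X_\alpha$ is a weak Hilbert space by [JP].

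For the lower bound we may assume $\varepsilon\le1/40$, since for larger $\varepsilon$ it suffices to make $c$ small. Put $L=\lfloor\log_{10}(1/(4\varepsilon))\rfloor$. For large $n$ let $p$ be the largest integer with $2n_{p+L-1}\le n$. Then $p\ge\max(L,p_0)$ and $n\le n_p^{2\cdot10^L}$, so that $n^\varepsilon\le n_p^{1/2}$.

Take $E\subset W_{p,L}\oplus_2 W_{p,L}$ as in Lemma 2.3. Choose a subspace $E_0$ of the summand $\ell_2$ with $\dim(E\oplus E_0)=n$. Suppose that $T$ fixes $E\oplus E_0$ and has rank at most $n+n^\varepsilon$. The coordinate projection onto $W_{p,L}\oplus_2W_{p,L}$ annihilates $E_0\subset TX_\alpha$. Hence the compression of $T$ to this summand fixes $E$ and has rank at most $\dim E+n^\varepsilon$. Lemma 2.3 gives $\|T\|\ge cL^\alpha$, and $L$ is of order $\log(1/\varepsilon)$. ∎

## §3. Related results and concluding remarks

**Corollary 3.1.** *Every separable weak Hilbert space has a Schauder basis.*

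**Proof:** Apply Proposition 1.7 to a dense sequence. Then $P_t\to I$ strongly, so the blocks $(P_t-P_{t-1})X$ form a finite dimensional decomposition. These blocks are uniformly Euclidean. Choose an orthonormal basis in each and list these bases in order. ∎

In [JN] a space is called *$h$-Hilbertian* if every $n$-dimensional subspace splits, with uniformly bounded projections, into a part of dimension $O(h(n))$ and a uniformly Euclidean part. Johnson and Naor asked whether each weak Hilbert space is log-Hilbertian, or at least $h$-Hilbertian for some $h(n)=o(n)$. The first answer is no and the second is yes.

**Corollary 3.2.** *(a) Every weak Hilbert space $X$ is $n^\varepsilon$-Hilbertian for all $\varepsilon>0$, and $d_n(X)=O((\log\log n)^\beta)$ for some $\beta<1$.*

*(b) The space $X_\alpha$ is not $h$-Hilbertian for any $h(n)=n^{o(1)}$, and $d_n(X_\alpha)\ge c(\log\log n)^\alpha$ for large $n$.*

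**Proof:** (a) Given $E$, apply Theorem 1.8 to $F=E\cap\ker P$ and write $E=F\oplus(E\cap\ker\Pi)$. For the second assertion take $\varepsilon=1/\log_2n$, so that $P=0$.

(b) Put $Z=W_{p,L}\oplus_2W_{p,L}$. By Lemma 2.3 every projection of $Z$ onto $E$ has norm at least $cL^\alpha$, so $d_Z\ge cL^\alpha$. For $L=p$ the quantity $\log\log\dim Z$ is of order $p$. This gives the bound on $d_n$.

Now suppose that $G\subset Z$ has codimension $k$ and $d_G\le D$. Since $Z$ is 1-complemented in $X_\alpha$, (0.1) for $X_\alpha^*$ gives $S:Z\to Z$ with $\|S\|\le C$, $\operatorname{rk}S\le Ck$ and $(I-S)Z\subset G$. Let $Q$ project $G$ onto $(I-S)E$ with $\|Q\|\le D$. Then $S+Q(I-S)$ fixes $E$, has norm at most $CD$, and has rank at most $\dim E+Ck$.

Fix $L$ with $cL^\alpha>CD$. For all large $p$, Lemma 2.3 then forces
$$Ck>n_p^{1/2}\ge(\dim Z)^{10^{-L}/2}.\qquad\blacksquare$$

**Remark:** Spaces which satisfy the Johnson–Lindenstrauss lemma have $d_n\le2^{2^{O(\log^*n)}}$ by [JN]. Hence $X_\alpha$ is a weak Hilbert space which fails that lemma.

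$$*\qquad*\qquad*$$

We turn to Problem 3.3 of [JP]. Let $\exp_h$ denote the $h$-fold iterate of the exponential function.

**Proposition 3.3.** *For all $K>1$ and $h\ge1$ there is a space $X$ isomorphic to $\ell_2$ with $k_X(K,n)\ge\exp_h(n)$ for all large $n$.*

**Proof:** Put $r=h+1$ and $\lambda=8rK$. For large $n$ let $N_0=n$ and $N_j=\lfloor\exp(N_{j-1}/(8\lambda^2))\rfloor$. Let $(e_i^j)_i$ be the unit vector basis of $H_j=\ell_2^{N_j}$.

For $1\le j\le r$ and $i\le N_j$ choose $a_i^j\in H_{j-1}$ at random, with independent coordinates $\pm N_{j-1}^{-1/2}$. As for (2.1), there is a choice with
$$|\langle a_i^j,a_{i'}^j\rangle|\le1/\lambda\quad(i\ne i'),\qquad\Big\|N_j^{-1}\sum_ia_i^j\otimes a_i^j-N_{j-1}^{-1}I_{H_{j-1}}\Big\|_{S_1}\le2(N_{j-1}/N_j)^{1/2}.$$

Let $X_n$ be $H_0\oplus\dots\oplus H_r$, with unit ball the convex hull of the Euclidean ball and the vectors $\pm\lambda(a_i^j-e_i^j)$. Then $|x|/(2\lambda)\le\|x\|\le|x|$. Testing on these generators shows that the functionals $a_i^j+e_i^j$ have norm at most 2 once $n\ge\lambda^2$.

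Suppose that $T$ fixes $H_0$ and $\|T\|\le K$. Its Euclidean norm is at most $2\lambda K$. Put $t_j=N_j^{-1}\sum_i\langle Te_i^j,e_i^j\rangle$, so that $t_0=1$. We have
$$|\langle T(a_i^j-e_i^j),a_i^j+e_i^j\rangle|\le2K/\lambda=1/(4r).$$
Average this over $i$. The two diagonal terms give $t_{j-1}-t_j+o(1)$ as $n\to\infty$. Each cross term averages to at most $2\lambda K(N_{j-1}/N_j)^{1/2}=o(1)$, because $a_i^j\in H_{j-1}$ and the $e_i^j$ are orthonormal.

Summing over $j$ gives $t_r\ge1/2$. Hence $\operatorname{rk}T\ge N_r/(4\lambda K)\ge\exp_h(n)$ for large $n$. Take $X=(\sum X_n)_2$. ∎

In [Ta] Maurey's unpublished result is reported with projections of norm $1+\varepsilon$. Proposition 3.3 shows that it cannot hold in that form: the constant must depend on the space.

The proof of Theorem 1.8 obtains $\beta$ from superreflexivity, and so leaves one quantitative point unsettled.

**Problem 3.4.** *How fast does the best exponent $\beta$ in (0.2) tend to 1 as the weak Hilbert constant tends to infinity?*
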